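\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Iterated collapse of compact $G_2$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\maketitle

\begin{abstract}
We construct closed simply connected manifolds with holonomy $G_2$ which collapse to a surface by the iterated mechanism proposed by Y.~Li. Circles of length $t^2$ fibre over K3 surfaces of diameter $t$, and the limit is a weighted maximal submanifold with walls and orientifold boundary. The examples come from a gluing theorem, for both $G_2$ and $Spin(7)$, which realizes global solutions whose K3 fibres are smooth and whose walls are mirrors of a finite symmetry group. We find such solutions through a real Monge--Amp\`ere equation.
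\end{abstract}

\section{Introduction}

This paper shows that the degeneration of $G_2$-metrics proposed by Li \cite{Li} occurs on closed manifolds. In that proposal most of the manifold is a circle bundle over a K3 fibration over a surface $S$. The circles shrink at exactly the rate at which the curvature of the bundle enters the limiting equation. The limit should be a \textbf{weighted maximal submanifold} of $H^2(K3,\R)$, with walls across which the Chern class jumps, and with a boundary along which dihedral ALF spaces break the circle symmetry. Li constructed formal local solutions, and left three tasks on the way to compact examples: to find topological data, to solve the global equation, and to perform the gluing. We carry out all three for a class of data.

Let $h_0,a_1,a_2>0$ with $a_1a_2=h_0+8$, and put
\[
h(p)=h_0+8\,\mathrm{dist}(p_1,2\Z)+8\,\mathrm{dist}(p_2,2\Z),\qquad p\in\R^2 .
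\]
Let $U$ be the convex solution of $\det D^2U=h$ for which $U-\frac12\sum a_ip_i^2$ is $2$-periodic. The lines $p_i=1$ are the walls, and cut the square $S=[0,2]^2$ into four chambers.

\begin{thm}\label{main}
There is a closed simply connected $7$-manifold $N$, with metrics $g_t$ of holonomy $G_2$ for all small $t>0$, such that as $t\to0$:
\begin{enumerate}
\item $(N,g_t)$ with its normalized volume converges in the measured Gromov--Hausdorff sense to $S$, with the metric $D^2U$ and the normalized measure $h\,dp_1dp_2$.
\item Over compact subsets of the open chambers, $N$ is a nontrivial circle bundle over a K3 fibration, and
\[
g_t=(1+o(1))\big(D^2U+t^2g_X(p)+t^4h^{-1}\vartheta^2\big).
\]
Here $\vartheta$ is a multiple of a connection form, and the periods of the hyperk\"ahler metrics $g_X(p)$ define a weighted maximal submanifold with weight $h$.
\item At scale $t^2$, the product of $\R^3$ with the double cover of the Atiyah--Hitchin manifold bubbles off over $\partial S$, and the product of $\R^3$ with Taub--NUT$/\pm1$ bubbles off over the walls.
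\end{enumerate}
\end{thm}

The weight has an isolated maximum, so the limit has no continuous symmetry. It is not one of the Calabi--Yau reductions of \cite[section 2.5]{Li}. Theorem \ref{main} follows from a general gluing result, Theorem \ref{gluing}, which also covers the $Spin(7)$ version of the proposal over $3$-dimensional bases. To our knowledge these are the first compact realizations of either version beyond the Calabi--Yau reductions. They are related to earlier work as follows.

\begin{itemize}
\item Foscolo \cite{Foscolo} glued dihedral ALF spaces into collapsing K3 metrics. Foscolo, Haskins and Nordstr\"om \cite{FHN,FHN2} constructed noncompact $G_2$-metrics with collapsing circles. In those constructions the base is flat or Calabi--Yau, and the circle length is constant to leading order.
\item Circle bundles whose Chern class jumps along a collapsing interval appear in the work of Hein, Sun, Viaclovsky and Zhang \cite{HSVZ} and of Sun and Zhang \cite{SunZhang}. The latter is the Calabi--Yau reduction of the present picture.
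\item The equation extends Donaldson's maximal submanifold equation \cite{Donaldson}. Our explicit solutions are a weighted form of the known link between that equation and the real Monge--Amp\`ere equation \cite{Baraglia}.
\item The involutions in our examples are of the kind used in Joyce's generalized Kummer construction \cite{Joyce}. The last step of Theorem \ref{main} uses the resolution theorem of Joyce and Karigiannis \cite{JK}.
\end{itemize}

The analytic idea is to avoid both higher order expansions and the linearization of the adiabatic equation. We prove that the $L^2$ projection onto exact forms is bounded on H\"older spaces, up to a factor $t^{-\delta}$ with $\delta$ arbitrarily small. At the scale of the base this uses only Hodge theory, and at all smaller scales it follows from Liouville theorems. Any approximate solution whose error is a positive power of $t$ can then be corrected.

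We do not complete the whole programme of \cite{Li}. Our K3 fibrations have finite monodromy and no Lefschetz fibres, and each wall must be fixed by a reflection symmetry. We also make no claim that the diffeomorphism type of $N$ is new.

\section{Global adiabatic data}

We work with $Spin(7)$-structures. The $G_2$ case is recovered by splitting off a circle.

\subsection{The ansatz}\label{ansatz}

A $4$-form on an $8$-manifold is \textbf{admissible} if it defines a $Spin(7)$-structure. The structure is torsion free exactly when the form is closed \cite[section 10.5]{Joyce}. Let $\varphi$ be a positive $3$-form on a $7$-manifold, $h$ a positive function, and $\vartheta$ a connection on a circle bundle with fibre $\R/\Z$. Then
\begin{equation}\label{Phi}
\Phi=\epsilon\vartheta\wedge\varphi+\psi,\qquad \psi=h^{2/3}*_\varphi\varphi
\end{equation}
is admissible, with metric $h^{1/3}g_\varphi+\epsilon^2h^{-1}\vartheta^2$. Throughout, $\epsilon=t^2$.

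Let $X$ be the oriented K3 manifold, and $V=H^2(X,\R)$ with its intersection form. Let $B$ be a closed connected oriented $3$-manifold, and $Y=B\times X$. Suppose we have a metric $g_B$ and a function $h>0$ on $B$, and hyperk\"ahler metrics $g_X(b)$ on $X$ whose volume forms $\mu$ have mass $h/2$. Suppose also that we have a section $\omega$ of $T^*B\otimes\Omega^2(X)$ of the form
\[
\omega=h^{-1/2}\sum e^i\wedge\omega_i .
\]
Here $e^i$ is an oriented orthonormal coframe of $g_B$, and $\omega_i$ is a hyperk\"ahler triple of $g_X(b)$, ordered so that $e^{123}-\sum e^i\wedge\omega_i$ is positive. Li's ansatz is (\ref{Phi}) with
\begin{equation}\label{phipsi}
\varphi=h^{-1/2}\vol_B-\epsilon\omega,\qquad \psi=\epsilon^2\mu-\epsilon h^{1/2}*_B\omega .
\end{equation}
Its metric is $g_B+\epsilon g_X+\epsilon^2h^{-1}\vartheta^2$.

Let $c\in V$ be the class of $d\vartheta$ on a K3 fibre. Passing to fibre cohomology in $d\Phi=0$ gives three conditions. First, the $V$-valued $1$-form $[\omega]$ is closed. We write it as $dH$, and then $g_B$ is the metric induced by the locally defined map $H$. The other two conditions form the \textbf{weighted maximal submanifold equation}
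\begin{equation}\label{wms}
dh=2c\cdot dH,\qquad d\big(h^{1/2}*_BdH\big)=h^{-1/2}c\,\vol_B .
\end{equation}

\subsection{ALF spaces}

Let $Z_0$ be the Atiyah--Hitchin manifold, which retracts onto $\mathbb{RP}^2$. For $m\ge3$, let $Z_m$ be the quotient of Taub--NUT space by the binary dihedral group of order $4(m-2)$. It is an orbifold ALF space of type $D_m$.

Let $\mathcal E$ be the unit tangent bundle of $S^2$, pulled back to $\R^3\setminus0$. It is a circle bundle of degree $2$ on which $O(3)$ acts, and $-1$ reverses the circle action. We use the following facts \cite{AH}, \cite[section 3]{Foscolo}. The group $SO(3)$ acts isometrically on $Z_m$ and rotates the hyperk\"ahler triple $\Omega_i$. The end of $Z_m$ is equivariantly the quotient of $\mathcal E^{m-2}$ by $-1$. On the end the curvature is $O(|y|^{-3})$, and for cyclic $(i,j,k)$
\begin{equation}\label{ALF}
\Omega_i=\theta\wedge dy_i+dy_j\wedge dy_k+O(|y|^{-1}),
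\end{equation}
where $\theta$ is the invariant connection. Each derivative of the error gains a factor $|y|^{-1}$. The signs come from the Gibbons--Hawking equation $d\theta=-*d\frac{2m-4}{4\pi|y|}$. The simply connected double cover of $Z_0$ has end $\mathcal E^{-1}/\pm1$.

\subsection{Mirror walls}

\begin{defn}\label{data}
A \textbf{global solution with mirror walls} consists of the following data.
\begin{itemize}
\item[(D1)] A finite group $\Gamma$ acts on $B$ and on $X$, effectively on $Y$, preserving the orientation of $X$. Let $\chi:\Gamma\to\{\pm1\}$ be the orientation character of $B$. We are given $h,\omega$ as in section \ref{ansatz}, with $\gamma^*h=h$ and $\gamma^*\omega=\chi(\gamma)\omega$. For some $\alpha\in(0,1)$, $h$ is $C^\alpha$, and $\omega$ is $C^\alpha$ on $B$ with values in $C^k(X)$ for every $k$.
\item[(D2)] A $\Gamma$-invariant disjoint union $L$ of submanifolds $L_j=W_j\times C_j$, with invariant labels $m_j\in\{0,3,4,\dots\}$. Here $W_j\subset B$ and $C_j\subset X$ are two-sided and orientable surfaces respectively. Each $L_j$ is a component of the fixed set of an involution $\gamma_j\in\Gamma$ with $\chi(\gamma_j)=-1$.
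\item[(D3)] A circle bundle $P\to Y\setminus L$ with a lift of the $\Gamma$-action, which preserves or reverses the circle action according to $\chi$. The real Chern class of $P$ vanishes on $B\times\{x\}$ for $x\notin\bigcup C_j$. Near $L_j$, the bundle $P$ is identified, equivariantly for the stabilizer of $L_j$, with the bundle $\mathcal E^{m_j-2}$ associated with the normal bundle of $L_j$ oriented by $\varphi$.
\item[(D4)] The form $[\omega]=dH$ is closed and (\ref{wms}) holds, both in the sense of distributions on $B$. Here $c(b)=c_1(P|_{\{b\}\times X})$ for $b\notin\bigcup W_j$.
\end{itemize}
The solution is \textbf{two dimensional} if $B=\Sigma\times S^1$, the group acts trivially on $S^1$, and all the data are invariant under rotation of $S^1$, with $P$ pulled back from $\Sigma\times X$.
\end{defn}

Since $\gamma_j^*\varphi=-\varphi$, the submanifold $L_j$ is coassociative, and $\varphi$ does orient its normal bundle. If $n_j$ is a signed distance to $W_j$, then $C_j$ is a complex curve for the K\"ahler form $\omega(\nabla n_j)$, and we orient it accordingly. By (\ref{phipsi}) and Stokes' theorem, $L_j$ contributes the jump
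\begin{equation}\label{jump}
(4-2m_j)[C_j]
\end{equation}
to $c$ as $n_j$ increases through zero.

In the quotient $B/\Gamma$ the walls become the orientifold boundaries of \cite[section 4.4]{Li}, and equivariance of $dH$ is the mixed boundary condition imposed there. Interior walls appear on passing to covers. The walls may cross, provided the curves above them are disjoint.

Let $M$ be the compact orbifold obtained from $P/\Gamma$ by filling in the end at each $L_j$ with the associated bundle with fibre $Z_{m_j}$.

\begin{thm}\label{gluing}
For every global solution with mirror walls and all small $t$, there is a torsion free $Spin(7)$-structure $\Phi_t$ on $M$ with the following properties.
\begin{enumerate}
\item At distance more than $3t^{5/4}$ from $L$, it differs from the ansatz (\ref{Phi}), (\ref{phipsi}) by $O(t^{\kappa/2})$, where $\kappa=\min(\alpha,\frac14)$.
\item At scale $t^2$ it converges near $L_j$ to the product $\R^4\times Z_{m_j}$, up to scale and the action of finite stabilizers.
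\item The measured Gromov--Hausdorff limit is $B/\Gamma$, with the metric $g_B$ and the normalized measure $h^{1/2}\vol_B$.
\end{enumerate}
If the solution is two dimensional, then $\Phi_t$ is $S^1$-invariant. It induces a torsion free $G_2$-structure on $M/S^1$ with the corresponding properties over $\Sigma/\Gamma$.
\end{thm}

\section{The approximate solution}

Fix smooth $\Gamma$-invariant metrics $\bar g_B,\bar g_X$. We measure forms on $Y$ with $\bar g_B+\epsilon\bar g_X$, adding $\epsilon^2\vartheta^2$ on $P$. Let $r$ be the distance to $L$, let $T(\sigma)=\{r<\sigma\}$, and put
\[
s=t^{5/4},\qquad w=\min(t,\epsilon+r).
\]
We use the same notation on $M$, extending $r$ by zero over the filled-in cores. The tube $T(\sigma)$ has relative volume $O(\sigma^3/t^2)$ for $\epsilon\le\sigma\le t$. Implied constants are independent of $t$. We identify $H^*(X,\R)$ with the $\bar g_X$-harmonic forms. All choices are made equivariantly, and also $S^1$-invariantly in the two dimensional case.

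\subsection{The connection}

\begin{lem}\label{connection}
There is a connection $\vartheta$ on $P$, with $\gamma^*\vartheta=\chi(\gamma)\vartheta$, whose curvature $F$ has no component with two legs along $B$ and satisfies
\[
|\nabla^kF|\lesssim\min(r,t)^{-2-k}.
\]
After an equivariant gauge transformation, $\vartheta$ differs near $L_j$ from the natural connection on $\mathcal E^{m_j-2}$ by a $1$-form whose $k$-th derivatives are $O(r^{-1-k})$.
\end{lem}

\begin{proof}
Let $\nu$ be the coordinate on the first factor of $\R\times X$. Cut off the curvature of the natural connection on $\mathcal E^{m_j-2}$ outside a neighbourhood of $\{0\}\times C_j$. Its exterior derivative extends to a smooth closed form, whose class in $H^3_c(\R\times X)=V$ is minus the class (\ref{jump}). By adding a smooth form we therefore obtain a closed form $R_j$, with the same singularity, which equals $\pm(2-m_j)[C_j]$ for $\pm\nu\ge1$. Put
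\[
F=c+\sum_j\Big((n_j/t,\mathrm{id}_X)^*R_j-\sgn(n_j)(2-m_j)[C_j]\Big),
\]
where the summands are extended by zero to $|n_j|>t$. Then average over $\Gamma$ with the character $\chi$. By (\ref{jump}) this form is smooth and closed on $Y\setminus L$. It has the stated type and bounds.

The class $[F]-c_1(P)$ vanishes on the spheres linking $L$, so it comes from $H^2(Y)=H^2(B)\oplus V$. It vanishes on generic slices $\{b\}\times X$ and $B\times\{x\}$, hence is zero. So $F$ is the curvature of a connection, which we make equivariant by averaging.

Near $L_j$, the difference between $F$ and the natural curvature is smooth, with $k$-th derivatives $O(t^{-2-k})$. It is odd under $\gamma_j$, so it pulls back to zero on $L_j$ and has a radial primitive. The rest of the difference between the connections is a closed odd $1$-form on the punctured tube. This is exact, because $\gamma_j$ acts trivially on $H^1(L_j)$, and a gauge transformation removes it.
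\end{proof}

\subsection{Gluing in the ALF fibrations}

Smooth $\varphi$ and $h$ in the $B$ variables, using the heat operator of $\bar g_B$ at time $t^2$. Call the results $\varphi_t,h_t$, and put
\[
\psi_t=h_t^{2/3}*_{\varphi_t}\varphi_t,\qquad \Phi_{out}=\epsilon\vartheta\wedge\varphi_t+\psi_t .
\]
Over a coordinate ball of radius $t$ in $B$, the forms $\varphi_t,\psi_t$ differ by $O(t^\alpha)$, with all derivatives at scale $t$, from the closed forms obtained by freezing (\ref{phipsi}) at the centre. Hence
\begin{equation}\label{mollify}
|\varphi_t-\varphi|+|\psi_t-\psi|\lesssim t^\alpha,\qquad |\nabla^kd\varphi_t|+|\nabla^kd\psi_t|\lesssim t^{\alpha-1-k}.
\end{equation}

At a point of $L_j$, choose oriented orthonormal normal coordinates $y_i$. Then $h_t^{1/2}\varphi_t=dy_{123}-\sum dy_i\wedge\tau_i$, for a self-dual triple $\tau_i$ on $TL_j$. With $\ell=\epsilon h_t^{-1/2}$, formula (\ref{Phi}) becomes
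\[
\vol_{L_j}+\ell\vartheta\wedge dy_{123}-\sum\tau_i\wedge(\ell\vartheta\wedge dy_i+dy_j\wedge dy_k).
\]
On the bundle with fibre $Z_{m_j}$, scaled to have asymptotic circle length $\ell$, we define the admissible form
\[
\Phi_{in}=\vol_{L_j}+\vol_{Z}-\sum\tau_i\wedge\Omega_i .
\]
Here the tangent bundle is split by the induced metric connection on the normal bundle. The expression is $SO(3)$-invariant, so it is globally defined.

All the data along $L_j$ vary at scale $t$, and with frozen data $\Phi_{in}$ is a closed product form. Thus $|\nabla^kd\Phi_{in}|\lesssim t^{-1}w^{-k}$ on $T(3s)$. By (\ref{ALF}) and Lemma \ref{connection},
\[
|\nabla^k(\Phi_{in}-\Phi_{out})|\lesssim (r/t+\epsilon/r)\,r^{-k},\qquad C\epsilon\le r\le3s .
\]
Interpolate between the two forms on $s\le r\le2s$, and project to the nearest admissible form. We obtain an admissible form $\Phi_0$ on $M$, with metric $g_0$, such that
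\begin{equation}\label{torsion}
|\nabla^kd\Phi_0|\lesssim t^\kappa w^{-1-k}\ \text{ on }M,\qquad |\Phi_0-\Phi|\lesssim t^\kappa+\epsilon/w\ \text{ for }r\ge C\epsilon .
\end{equation}
Here $\Phi$ is the unsmoothed ansatz. In orbifold charts, $\epsilon^{-2}g_0$ has uniformly bounded geometry.

\subsection{A nearby closed form}

Estimate (\ref{torsion}) is local, and did not use (D4). The role of the adiabatic equation is to provide a closed form close to $\Phi_0$.

\begin{prop}\label{closed}
There is a continuous, weakly closed $4$-form $\Phi'$ on $M$ with
\[
|\Phi'-\Phi_0|\lesssim t^\kappa\ \text{ outside }T(2s),\qquad \avg_M|\Phi'-\Phi_0|^2\lesssim t^{2\kappa}.
\]
\end{prop}

\begin{proof}
Let $\pp$ be the harmonic projection on $(X,\bar g_X)$, and let $K$ be the composite of the Green operator with $d_X^*$. Applied fibrewise, they satisfy $1-\pp=dK+Kd$ on $Y$. Both are bounded on $C^0(X)$. Since $K$ lowers the fibre degree by one, in our norms
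\[
\sup|K\eta|\lesssim t\sup|\eta| .
\]

The form $\pp\varphi=h^{-1/2}\vol_B-\epsilon\,dH$ is closed. The restriction of $F$ to a fibre has class $c$, the form $F$ has no component with two legs along $B$, and $H^3(X)=0$. Therefore
\[
\pp(F\wedge\pp\varphi)=h^{-1/2}c\wedge\vol_B-\epsilon\,(c\cdot dH)\wedge[\mathrm{pt}].
\]
So the two equations (\ref{wms}) say exactly that
\begin{equation}\label{cohom}
d(\pp\psi)=-\epsilon\,\pp(F\wedge\pp\varphi).
\end{equation}

The form $\pp\varphi$ is odd under $\gamma_j$, so it pulls back to zero on $L$. On $T(s)$ it has a radial primitive $\beta$ with $|\beta|\lesssim r$. Take a cutoff $\zeta$, supported in $T(s)$ and equal to $1$ on $T(s/2)$, and put
\[
\Lambda=(1-\zeta)K\varphi_t-\zeta\beta,\qquad \varphi'=\pp\varphi+d\Lambda .
\]
Then $\varphi'$ is closed and vanishes on $T(s/2)$. We have $|\Lambda|\lesssim t$ and $|\varphi'|\lesssim t/s=t^{-1/4}$. Outside $T(s)$, (\ref{mollify}) gives
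\[
\varphi'-\varphi_t=\pp(\varphi-\varphi_t)-Kd\varphi_t=O(t^\alpha).
\]

The form $F\wedge\varphi'$ is continuous and closed on all of $Y$. Since $|\Lambda|\lesssim r$ near $L$, we also have $d(F\wedge\Lambda)=F\wedge d\Lambda$ as currents on $Y$. Define
\[
\psi'=\pp\psi+dK\psi_t-\epsilon\,\pp(F\wedge\Lambda)-\epsilon K(F\wedge\varphi').
\]
By (\ref{cohom}),
\[
d\psi'=-\epsilon\,\pp(F\wedge\varphi')-\epsilon\,dK(F\wedge\varphi')=-\epsilon F\wedge\varphi'.
\]
We estimate the terms of $\psi'$.
\begin{itemize}
\item The sum of the first two is $\psi_t+O(t^\alpha)$, as for $\varphi'$.
\item We have $|\epsilon F\wedge\Lambda|\lesssim t\epsilon/s^2=t^{1/2}$ outside $T(s/2)$, and $|\epsilon F\wedge\Lambda|\lesssim\epsilon/r$ inside. The singularity $1/r$ is uniformly integrable on the K3 fibres. So the third term is continuous and $O(t^{1/2})$.
\item The last term is continuous and $O(t\cdot\epsilon s^{-2}\cdot t^{-1/4})=O(t^{1/4})$.
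\end{itemize}

Finally, choose a smooth map $q:Y\to Y$ with bounded derivative. We require it to be the identity outside $T(s/2)$, to preserve $T(s/2)$, and to be the projection to $L$ on $T(s/4)$. On $T(s/2)$ we have $\varphi'=0$ and $d\psi'=0$. Hence
\[
\Phi'=\epsilon\vartheta\wedge\varphi'+q^*\psi'
\]
is closed and $\Gamma$-invariant on $P$. Over $T(s/4)$ it is pulled back from $L$, so it extends over the ALF bundles. The pointwise estimate has been proved. On $T(2s)$ we have $|\Phi'|\lesssim t^{-1/4}$, and this tube has relative volume $O(t^{7/4})$. This gives the averaged estimate.
\end{proof}

\section{Perturbation to a torsion free structure}

Fix $0<\delta<\frac14$.

\subsection{A Liouville theorem}

\begin{lem}\label{liouville}
Let $Z$ be a closed Riemannian manifold or one of the $Z_m$, and let $k\ge1$. Let $x$ be a closed and coclosed form on $\R^k\times Z$. Suppose that
\[
\avg_{B(q,\rho)}|x|^2\le C\rho^{-2\delta}\qquad\text{for all }q\text{ and all }\rho\ge1 .
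\]
Then $x=0$.
\end{lem}

\begin{proof}
For $m\ge3$ we lift to Taub--NUT space. By elliptic estimates $x$ is bounded. We use Walpuski's lemma \cite[Lemma A.1]{Walpuski}: if $Z$ has bounded geometry and subexponential volume growth, and $D$ is a nonnegative self-adjoint uniformly elliptic second order operator on $Z$ with bounded coefficients and first derivatives, then bounded solutions of $(\Delta_{\R^k}+D)x=0$ are constant along $\R^k$. Taking $D$ to be the Hodge Laplacian settles the case of closed $Z$.

For $Z=Z_m$, the coefficients of $x$ are closed and coclosed forms on $Z$. They are $O(|y|^{-\delta})$, by elliptic estimates on balls of radius comparable to $|y|$, with the circle unwrapped. The Bochner formula and the maximum principle kill all components except the anti-self-dual $2$-forms.

Let $x$ now denote a closed anti-self-dual form. The refined Kato inequality $|\nabla x|^2\ge\frac32|\nabla|x||^2$ of \cite{Seaman} gives
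\[
\Delta|x|^{1/2}\ge-C|y|^{-3}|x|^{1/2}
\]
weakly on the end, where $\Delta=\mathrm{div}\,\nabla$. For $0<a<1$, the function $|y|^{-a}$ is a supersolution near infinity. Compare $|x|^{1/2}$ with $A|y|^{-9/10}+\eta|y|^{-\delta/4}$ and let $\eta\to0$. This gives $x=O(|y|^{-9/5})$, so $x\in L^2$.

By \cite{Hitchin} and \cite[section 7]{HHM}, the manifold $Z_0$ has no $L^2$ harmonic forms. On Taub--NUT space they are spanned by the derivative of the $1$-form dual to the triholomorphic Killing field. The binary dihedral group reverses this field, so no nonzero $L^2$ harmonic form descends to $Z_m$.
\end{proof}

\subsection{The Morrey estimate}

On $(M,g_0)$ define
\[
\norm{x}_{\mathcal M}=\sup_{q\in M,\ 0<\rho\le1}\ \rho^\delta\Big(\avg_{B(q,\rho)}|x|^2\Big)^{1/2}.
\]
This norm rules out concentration along the walls, whereas at large distances it forces decay. The following argument is in the spirit of the compactness methods of \cite{AvellanedaLin,Simon}.

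\begin{prop}\label{morrey}
Let $x$ be a continuous form on $M$ with
\[
dx=df_1+f_3,\qquad d^*x=d^*f_2,
\]
where $f_3$ is supported in $T(t)$. For small $t$,
\[
\norm{x}_{\mathcal M}\le C_\delta\Big(\sup|f_1|+\sup|f_2|+\sup w|f_3|+\big(\avg_M|x|^2\big)^{1/2}\Big).
\]
\end{prop}

\begin{proof}
Otherwise there are $t_n\to0$ and forms $x_n$ of norm $1$ for which the bracket tends to zero. Choose balls $B(q_n,\rho_n)$ realizing at least half of the norm. Then $\rho_n\to0$, since balls of a fixed radius have a definite fraction of the volume. Multiply $x_n$ and the $f_i$ by $\rho_n^\delta$, so that
\begin{equation}\label{normalized}
\avg_{B(q_n,\rho_n)}|x_n|^2\ge\tfrac14,\qquad \avg_{B(q,\sigma\rho_n)}|x_n|^2\le\sigma^{-2\delta}
\end{equation}
for all $q$ and all $\sigma\le\rho_n^{-1}$. We rescale distances by $\rho_n^{-1}$, lift to orbifold charts, and pass to subsequences freely.

We repeatedly use the following consequence of the ellipticity of $d+d^*$. Suppose metrics on a fixed domain converge uniformly to a smooth metric, the forms $x_n$ are bounded in $L^2$, and $dx_n$, $d*x_n$ tend to zero in $H^{-1}_{loc}$. Then a subsequence converges strongly in $L^2_{loc}$ to a closed and coclosed form.

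\medskip
\textbf{Case 1: $\rho_n=O(\epsilon)$.} The rescaled spaces converge to $\R^8$, $\R^7\times S^1$ or $\R^4\times Z_m$. Since $w\gtrsim\rho_n$, the rescaled $f_3$ tends to zero. The forms converge strongly, and by (\ref{normalized}) the limit contradicts Lemma \ref{liouville}.

\medskip
\textbf{Case 2: $\epsilon\ll\rho_n=O(t)$.} The rescaled copies of $Y$ converge to $Y_\infty=\R^7$ or $\R^3\times X$. The set $L$ converges to a possibly empty submanifold $L_\infty$ of codimension $3$.

On compact sets away from $L_\infty$ we have $\rho_n\epsilon|F|\to0$. After unwrapping the circle, the metrics therefore converge locally uniformly to that of $Y_\infty\times\R$. The lifted forms are periodic along $\R$, with periods tending to zero. They converge strongly to a closed and coclosed form on $(Y_\infty\setminus L_\infty)\times\R$ which is invariant along $\R$.

By (\ref{normalized}), the $\sigma$-neighbourhood of $L_\infty$, including the cores, carries $L^2$ mass $O(\sigma^{3-2\delta})$ in any bounded region. So the limit is nonzero. Cutting off a test form in this neighbourhood produces an error $O(\sigma^{2-\delta})$, so the equations hold across $L_\infty$. This again contradicts Lemma \ref{liouville}.

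\medskip
\textbf{Case 3: $t\ll\rho_n\ll1$.} The points $q_n$ project to points converging to some $b_\infty\in B$. The rescaled base converges to $\R^3$, and the walls converge to a finite union $\mathcal W$ of planes. By (\ref{normalized}), the $\sigma$-neighbourhood of $\mathcal W$ carries mass $O(\sigma^{1-2\delta})$ in any bounded region. We proceed in three steps.

\emph{The forms become harmonic along the fibres.} Write $x_n$ in the splitting given by $B$, $X$ and $\epsilon\vartheta$. Define $x_n^\flat$ by averaging over the circle and projecting to $g_X(b_\infty)$-harmonic forms on $X$.

Consider first a closed and coclosed form $x$ on $B_R\times X\times\R$, invariant along $\R$. The function $u=\int_X|x-x^\flat|^2$ satisfies $\Delta u\ge\lambda u$, where $\lambda>0$ comes from the spectral gap of $X$. Hence
\[
\int_{B_1}u\le C_0R^{-4}\int_{B_R\times X}|x|^2,
\]
with $C_0$ independent of $R$.

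Now fix $R$, and a compact subset of $\R^3\setminus\mathcal W$. Apply the compactness of Case 2 at scale $t$. For large $n$ and every point of this subset, the same inequality holds for $x_n$ over the base balls of radii $t$ and $Rt$, with constant $2C_0$, and with an added term $C_R(\sup|f_1|+\sup|f_2|)^2$ times the volume. Sum over a cover by balls of radius $t$, for which the larger balls overlap $O(R^3)$ times. Letting $n\to\infty$ and then $R\to\infty$, we get
\begin{equation}\label{flat}
x_n-x_n^\flat\to0\quad\text{in normalized }L^2_{loc}\text{ over }\R^3\setminus\mathcal W.
\end{equation}

\emph{The fibre periods satisfy equations across the walls.} Let $\zeta$ be a cutoff vanishing on $T(C\epsilon)$ and equal to $1$ outside $T(2C\epsilon)$. For $v$ in a basis of $H^k(X)$, take the test forms
\[
\hat v=t^k\zeta v\qquad\text{and}\qquad\hat v=t^k\zeta\,\epsilon\vartheta\wedge v .
\]
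They satisfy $|\hat v|\lesssim1$ and $|d\hat v|\lesssim\epsilon/w^2$. Integrate $x\wedge\hat v$ over the fibres $X\times S^1$ and divide by $t^4\epsilon$. This defines a form $y(x)$ on $B$ with values in $H^*(X\times S^1)$.

The derivative $dy(x_n-f_1)$ is bounded by the fibre average of
\[
(\epsilon/w^2)|x_n-f_1|+|f_3| .
\]
Over a base ball of radius $O(\rho_n)$, the region where $w$ is comparable to $\sigma<t$ has relative volume $O(\sigma^3/(t^2\rho_n))$. By (\ref{normalized}) and $\epsilon=t^2$, it contributes $O((\sigma/\rho_n)^{1-\delta})$ to the average of the first term. These contributions have a bounded dyadic sum, and the region $w=t$ also contributes $O(1)$. Likewise the average of $|f_3|$ is $O(\rho_n^{-1}\sup w|f_3|)$.

Rescaling multiplies the derivative by $\rho_n$. Hence $dy(x_n-f_1)\to0$ in $L^1_{loc}(\R^3)$. It also tends to zero in $L^2_{loc}(\R^3\setminus\mathcal W)$, where $w=t$ and $f_3=0$. The same statements hold for $dy(*x_n-*f_2)$.

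\emph{Passage to the limit.} Off $\mathcal W$, (\ref{flat}) shows that $y(x_n)$ determines $x_n$ up to $o(1)$ in $L^2_{loc}$. It also shows that $y(*x_n)=\star y(x_n)+o(1)$, where $\star$ is the Hodge star of $\R^3$ tensored with a constant linear isomorphism. So $y(x_n)$ converges strongly off $\mathcal W$ to a form $y$. There is no concentration of mass on $\mathcal W$. Consequently $y\ne0$, and $dy=0=d\star y$ on all of $\R^3$. The bound (\ref{normalized}) passes to $y$, contradicting Lemma \ref{liouville}.
\end{proof}

\subsection{Proof of Theorem \ref{gluing}}

Take $\delta=\kappa/20$. Let $\norm{\cdot}$ be the $C^{1,1/2}$ norm of forms with derivatives measured at scale $\epsilon$. Let $\Pi$ and $\Pi^*$ be the $L^2(g_0)$ projections onto exact and coexact $4$-forms.

The form $x=\Pi f$ is closed, satisfies $d^*x=d^*f$, and has $L^2$ norm at most that of $f$. Proposition \ref{morrey} bounds its averages over balls of radius $\epsilon$ by $C\epsilon^{-\delta}\sup|f|$. Schauder estimates at scale $\epsilon$, and the identity $\Pi^*=*\Pi*$, then give
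\begin{equation}\label{projection}
\norm{\Pi f}+\norm{\Pi^*f}\lesssim t^{-\kappa/10}\norm{f}.
\end{equation}

Next put $x=\Pi^*\Phi_0=\Pi^*(\Phi_0-\Phi')$. By Proposition \ref{closed}, $\avg_M|x|^2\lesssim t^{2\kappa}$. Let $\zeta$ be a cutoff equal to $1$ on $T(2s)$ and supported in $T(3s)$. Then $d^*x=0$, and $dx=d\Phi_0=df_1+f_3$, where
\[
f_1=(1-\zeta)(\Phi_0-\Phi'),\qquad f_3=d\zeta\wedge(\Phi_0-\Phi')+\zeta\,d\Phi_0 .
\]
Both $|f_1|$ and $w|f_3|$ are $O(t^\kappa)$. Proposition \ref{morrey}, (\ref{torsion}) and Schauder estimates give
\[
\norm{x}\lesssim t^{9\kappa/10}.
\]
The form $\Phi_0-x$ is closed.

We now follow Joyce's formulation of the torsion free condition \cite[section 10.5]{Joyce}. For small anti-self-dual $\xi$, there is a self-dual form $Q(\xi)=O(|\xi|^2)$, depending smoothly and pointwise on $\xi$, such that $\Phi_0+\xi+Q(\xi)$ is admissible. Put $\mathcal T=1+\Pi-\Pi^*$. For self-dual $u$, the form $\mathcal Tu$ is closed, and its self-dual part is $u$, because $*\Pi u=\Pi^*u$. So the closed form
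\[
\Phi_t=\Phi_0-x+\mathcal Tu
\]
is admissible provided
\[
u=x^++Q(\xi),\qquad \xi=(\mathcal Tu-x)^-.
\]
On the ball $\norm{u}\le t^{4\kappa/5}$, (\ref{projection}) gives $\norm{\xi}\lesssim t^{7\kappa/10}$. For small $t$ the right hand side therefore maps this ball to itself, with Lipschitz constant $O(t^{3\kappa/5})$. Its fixed point gives a closed admissible form with $\norm{\Phi_t-\Phi_0}\lesssim t^{7\kappa/10}$. The form is smooth, since $d(\Phi_0+\xi+Q(\xi))=0$ is overdetermined elliptic.

Statements 1 and 2 follow from the construction of $\Phi_0$. For statement 3, the fibres over $B$ have diameter $O(t)$ and volume asymptotically proportional to $h^{1/2}$. The tubes $T(3s)$ have vanishing width and relative volume. They create no shortcuts, since the metric there dominates $1-o(1)$ times the metric of $W_j$.

In the two dimensional case the fixed point is $S^1$-invariant, by uniqueness. The generator of the action is a Killing field on a compact Ricci flat orbifold, so it is parallel. Contracting $\Phi_t$ with the corresponding unit vector field gives the torsion free $G_2$-structure on $M/S^1$. \qed

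\section{Compact examples}

Let $I=\{1,2\}$ or $\{1,2,3\}$. Take $B=\R^3/(2\Z)^3$, with coordinates $p_i$. We construct a global solution with $\Gamma=(\Z/2)^I$, which is two dimensional when $I=\{1,2\}$.

\subsection{The K3 surfaces}

On $T^4=\R^4/\Z^4$ consider the commuting involutions
\[
\begin{split}
\rho_1(x)&=(x_0,\ x_1,\ -x_2,\ \tfrac12-x_3),\\
\rho_2(x)&=(x_0,\ \tfrac12-x_1,\ x_2,\ -x_3),\\
\rho_3(x)&=(x_0,\ -x_1,\ \tfrac12-x_2,\ x_3).
\end{split}
\]
They commute with $-1$, and the group they generate permutes the sixteen $2$-torsion points freely. The maps $-\rho_i$ and $\pm\rho_i\rho_j$, for $i\neq j$, have no fixed points.

Hence on the Kummer resolution $X$, the fixed set $C^i$ of $\rho_i$ consists of two homologous tori, disjoint from the exceptional spheres. The three sets $C^i$ are pairwise disjoint, and $\rho_1\rho_2$ acts freely. Let $\sigma_i=2[dx_j\wedge dx_k]$, for cyclic $(i,j,k)$, be the class of one torus, so that $[C^i]=2\sigma_i$.

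For a positive definite symmetric matrix $A$, the forms
\[
\omega_i^A=dx_0\wedge dx_i+2\sum_l A_{il}\,\beta_l,\qquad \beta_l=dx_j\wedge dx_k\ \ \text{for cyclic }(l,j,k),
\]
span the self-dual forms of a flat metric. The pair $\omega_1^A,\omega_2^A$ determines a complex structure on $T^4$. Blow up the singular points of $T^4/\pm1$ for this structure, and let $e=-\eta\sum E_k$, where $E_k$ are the exceptional curves.

Let $A$ range over a compact convex set $\mathcal A$, invariant under conjugation by diagonal sign matrices. For small $\eta>0$, the component of $[\omega_3^A]+e$ orthogonal to $[\omega^A_1],[\omega_2^A]$ is a K\"ahler class. Yau's theorem then gives a triple of forms, spanning the K\"ahler forms of a hyperk\"ahler metric, in the classes
\[
[\omega_1^A],\qquad[\omega_2^A],\qquad[\omega_3^A]+e .
\]
The triple depends smoothly on $A$.

By uniqueness in Yau's theorem, $\rho_i$ acts on this family. It covers conjugation of $A$ by the $i$-th sign change, preserves the $i$-th form, and reverses the other two. Radial parallel transport from a diagonal matrix, using an invariant connection, trivializes the family equivariantly. We may thus regard the triples as forms on the fixed manifold $X$.

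Put
\[
k_1=[dx_0\wedge dx_1],\qquad k_2=[dx_0\wedge dx_2],\qquad k_3=[dx_0\wedge dx_3]+e-\tfrac12(e\cdot e)\sigma_3 .
\]
Then
\[
k_i\cdot k_j=\sigma_i\cdot\sigma_j=0,\qquad k_i\cdot\sigma_j=\delta_{ij}.
\]
After a shift of $A_{33}$ by $\frac12e\cdot e$, the classes of our triple are $k_i+\sum_jA_{ij}\sigma_j$. In this parametrization, any compact set of positive matrices is covered once $\eta$ is small.

\subsection{The Monge--Amp\`ere equation}

For $h_0>0$ and $|p_i|\le1$, put
\[
h=h_0+8\sum_{i\in I}|p_i|,\qquad c=4\sum_{i\in I}\sgn(p_i)\,\sigma_i .
\]
Choose $a_i>0$ whose product is the mean of $h$. There is a strictly convex $C^{2,\alpha}$ solution of
\[
\det D^2U=h
\]
with $U-\frac12\sum a_ip_i^2$ periodic, and it is unique up to a constant. This is the periodic existence theorem, see \cite{CaffarelliLi}, together with Caffarelli's estimates \cite{Caffarelli}. By uniqueness $U$ is even in each $p_i$. When $I=\{1,2\}$ we take $a_3=1$, and then $U=U(p_1,p_2)+\frac12p_3^2$.

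\begin{lem}
The map $H=\sum_i\big(p_ik_i+\frac12(\partial_iU)\sigma_i\big)$ induces the metric $g_B=D^2U$ and solves (\ref{wms}).
\end{lem}

\begin{proof}
We have $\partial_iH=k_i+\frac12\sum_lU_{il}\sigma_l$. This gives the metric, and also $2c\cdot dH=dh$. Since $\det g_B=h$, the matrix $h^{1/2}\sqrt{\det g_B}\,g_B^{ij}$ equals $hU^{ij}$, where $U^{ij}$ is the inverse Hessian. The cofactor matrix $hU^{ij}$ is weakly divergence free. Hence
\[
\sum_{i,j}\partial_j\big(hU^{ij}\partial_iH\big)=\tfrac12\sum_l(\partial_lh)\,\sigma_l=c=h^{-1/2}c\sqrt{\det g_B}.\qedhere
\]
\end{proof}

Let $\omega=\sum dp_i\wedge\omega_i$, where $\omega_i$ is now the triple with periods $\partial_iH$. For $i\in I$, let $\gamma_i$ act by $p_i\mapsto-p_i$ on $B$ and by $\rho_i$ on $X$. Then $\gamma_i^*\omega=-\omega$, so (D1) holds. Let $L$ be the union of the fixed sets
\[
\{p_i=0\}\times C^i,\qquad \{p_i=1\}\times C^i,\qquad i\in I .
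\]
They are disjoint. We label the first kind by $m=0$ and the second by $m=4$.

\subsection{The circle bundle}

Consider the cooriented codimension two chain
\[
\sum_{i\in I}\Big(\{0<p_i<1\}\times C^i-\{-1<p_i<0\}\times C^i\Big).
\]
It is a cycle in $Y\setminus L$. It defines a circle bundle $P'$, with a section away from the chain which winds once around it.

Each $\gamma_i$ reverses the sign of the chain. Indeed, $\gamma_i$ exchanges the two halves of the $i$-th summand, and for $j\ne i$ the involution $\rho_i$ reverses the coorientation of $C^j$. So $\Gamma$ lifts to $P'$, preserving the section and reversing the circle action according to $\chi$.

Put $P=(P')^2$. It is trivial over $B\times\{x\}$ for $x\notin\bigcup C^i$, and its fibre class is the class $c$ above. By (\ref{jump}), its degree around $L$ is $-4$ at $p_i=0$ and $+4$ at $p_i=1$, in agreement with the labels.

It remains to check the local condition in (D3). Near a component $L_j$, the bundle $P'\otimes\mathcal E^{-(m_j-2)/2}$ has degree zero on the linking spheres. Using an invariant connection which is flat along these spheres, we identify it equivariantly with the pullback of a circle bundle on $L_j$. The involution $\gamma_j$ reflects each fibre of this bundle, and fixes a pair $\pm v$. Then $v^2$ is an invariant trivialization of the square. This is the required identification of $P$ with $\mathcal E^{m_j-2}$.

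All of Definition \ref{data} now holds. For $I=\{1,2,3\}$, Theorem \ref{gluing} gives compact orbifolds with torsion free $Spin(7)$-structures which collapse to the cube $[0,1]^3$, with the metric $D^2U$. For $I=\{1,2\}$ it gives a compact $G_2$-orbifold $O$ which collapses to $[0,1]^2$.

\subsection{Proof of Theorem \ref{main}}

\textbf{Passing to a cover.} Let $I=\{1,2\}$, and drop the variable $p_3$. Pull $P'$ back to $(\R/4\Z)^2\times X$, minus the preimage of $L$. Divide by $\Gamma=\langle\gamma_1,\gamma_2\rangle$, still acting by $p_i\mapsto-p_i$. The result is a finite cover of $P/\Gamma$, lying over $S=[0,2]^2$. We extend it to an orbifold cover $O'\to O$.

Over the walls $p_i=1$, the transverse end is a degree two circle bundle. It is filled by Taub--NUT$/\pm1$, which covers $Z_4$.

Over $\partial S$, the transverse end is a double cover of the end of $Z_0$, to which the fibre loop of $P$ does not lift. The end has fundamental group the quaternion group, so there are exactly two such covers. One of them is the end of the simply connected cover of $Z_0$. The two are exchanged by rotating the fibres of $P$ through half a turn, and this rotation commutes with $\Gamma$. We use this freedom when choosing the identification in (D3), once for each orbit of components. The ends over $\partial S$ are then filled by the simply connected cover.

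Since $\rho_1\rho_2$ acts freely, no further singularities occur. Thus $O'$ has a torsion free $G_2$-structure, and is singular only along a closed $3$-manifold $L'$ over the walls, where it is modelled on $\R^3\times\R^4/\pm1$.

The underlying space of $O'$ is simply connected. The circle fibre is killed at $L'$. Modulo this fibre, the fundamental group of the outer region is the group generated by the reflections in the four sides of $S$, because $X$ is simply connected. Each reflection has a lift which is a loop in a simply connected ALF fibre.

\medskip
\textbf{A harmonic form.} We claim that $L'$ carries a nowhere vanishing harmonic $1$-form for small $t$. A related use of collapsing K3 fibrations to find such forms appears in \cite{CPS}.

Each component of $L'$ is $C\times S^1$, or its quotient by a free involution which reverses the orientation of the torus $C$. In either case choose a nonzero invariant class in $H^1(C)$, and work equivariantly on $C\times S^1$. The induced metric is within $O(t^{\kappa/2})$ of the model $g_B|_{S^1}+t^2g_X(p)|_C$, and is bounded in $C^{1,1/2}$ at scale $\epsilon$.

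Let $\lambda_0$ be $t$ times the fibrewise harmonic representative of the class. It is weakly coclosed for the model metric. Its length is bounded above and below, since a nonzero harmonic $1$-form on a $2$-torus has no zeros. Write
\[
\lambda_0=t(\lambda_C+d_Cf),
\]
with $\lambda_C$ a fixed closed form. Smoothing $f$ along $S^1$ at scale $t$ gives a closed form $\lambda'=t(\lambda_C+df_t)$, with $|\lambda'-\lambda_0|\lesssim t^\alpha$. Therefore the harmonic representative is $\lambda'+x$, where $x$ is exact and $d^*x=d^*f_2$ with $|f_2|\lesssim t^{\kappa/2}$.

Proposition \ref{morrey} holds on $C\times S^1$, with the same proof. The limit spaces are now $\R^3$, $\R\times C$ and $\R$, and there is no circle bundle and there are no walls. Hence the $L^2$ averages of $x$ at scale $\epsilon$ are bounded by a positive power of $t$. Elliptic estimates bound $x$ in $C^1$ at that scale. So $\sup|x|\to0$, which proves the claim.

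\medskip
\textbf{Resolution.} We apply the theorem of Joyce and Karigiannis in its orbifold form \cite[Theorem 1.1 and section 6.5]{JK}. It concerns a compact torsion free $G_2$-orbifold whose singular locus is modelled on $\R^3\times\R^4/\pm1$ and carries a nowhere vanishing harmonic $1$-form. Replacing the singularities by a bundle of Eguchi--Hanson spaces gives a closed manifold $N$, with torsion free $G_2$-structures converging to that of the orbifold. The fundamental group of $N$ is that of the underlying space of the orbifold.

In our case $N$ is simply connected, so the holonomy is $G_2$ \cite[Proposition 10.2.2]{Joyce}. Its diffeomorphism type does not depend on $t$, since the harmonic forms are homotopic through nowhere vanishing forms. For each $t$, choose the resolution parameter sufficiently small compared with $t^2$. The three assertions of Theorem \ref{main} then follow from those of Theorem \ref{gluing}. The limit measure is proportional to $h^{1/2}\sqrt{\det D^2U}\,dp=h\,dp$, and the circle bundle in each chamber has Chern class $\pm2\sigma_1\pm2\sigma_2\neq0$. \qed

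\section{Open questions}

\begin{itemize}
\item Can the walls be freed from the symmetry assumption? The Monge--Amp\`ere reduction solves (\ref{wms}) equally well for walls at other positions $p_i=\mathrm{const}$. The obstacle lies in Lemma \ref{liouville}. Without the reflection, the $L^2$ harmonic form of Taub--NUT space survives, and it records the motion of the wall.
\item Can Lefschetz fibres be included? The vanishing cycles carry localized harmonic forms, which the norm of Proposition \ref{morrey} does not accommodate.
\item Do the $Spin(7)$-orbifolds over the cube have smooth resolutions with holonomy $Spin(7)$?
\end{itemize}

\end{document}
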